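\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\d}{\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ran}{\mathrm{Ran}\,}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Asymptotic completeness for many electrons]{Asymptotic Completeness for Many Electrons\\ in Non-relativistic QED}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic completeness for any number of electrons that repel each other by Coulomb forces and are minimally coupled to massless photons. The coupling is weak, the energy lies below the Cherenkov threshold, and the form factor vanishes to high order at zero frequency. There is no infrared cutoff and no assumption on the number of emitted photons. The proof combines a unitary dressing transformation with Kato's theory of smooth perturbations.
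\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the large-time behavior of $N$ non-relativistic electrons that repel each other and emit and absorb photons. The Hamiltonian is
\begin{equation}\label{eq:H}
H:=\sum_{j=1}^N\frac12\big(p_j-\alpha^{\frac12}A(x_j)\big)^2+\sum_{i<j}\frac{\alpha}{|x_i-x_j|}+H_f ,
\end{equation}
with notation explained below. We prove \emph{asymptotic completeness}: for small $\alpha$, every state whose energy is too low for Cherenkov radiation resolves, as $t\to\pm\infty$, into $N$ dressed electrons on their mass shells and a state of free photons. Hence the scattering operator, which contains M{\o}ller scattering, Compton scattering and bremsstrahlung to all orders, is unitary. We also obtain a limiting absorption principle (LAP) that is uniform down to the bottom of the spectrum.

For one electron, Chen, Faupin, Fr\"ohlich and Sigal \cite{CFFS} proved a LAP and local decay at small total momentum, and they conjectured that all low-energy states relax to the mass shell. Asymptotic completeness for one electron was proven by Fr\"ohlich, Griesemer and Schlein \cite{FGS2}, for a weakly coupled scalar field with an infrared cutoff. The cutoff bounds the number of interacting bosons by the energy. For massive bosons, Dybalski and M{\o}ller \cite{DM} treated one electron at any coupling, below the two-boson threshold. More is known when the matter stays localized; see \cite{DG,FGS1,FS,DGK}. One-electron scattering states with no infrared regularization are constructed in \cite{Pi,CFP}. States with several electrons are constructed in \cite{Al} for massive bosons and in \cite{DP} for two electrons in the infrared-regular massless Nelson model. These constructions do not address completeness.

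With two or more electrons, a photon emitted by one of them can be absorbed by another at an arbitrarily late time. Moreover, the dispersion law of a dressed electron is not quadratic, so that $N$-body Schr\"odinger theory \cite{De} does not apply even if no photons are present. We know of no published completeness theorem for several electrons that are free to separate and are coupled to the quantized radiation field, with or without an infrared cutoff.

Our result has a limitation that should be stated at once. We assume that the form factor vanishes at $k=0$ to a high, finite order. Photons of arbitrarily low frequency then interact, the mass shell is not isolated, and the energy does not bound the photon number. But the unregularized form factor of \cite{CFFS,CFP} is \emph{not} covered. For it, moving dressed electrons are not vectors in Fock space \cite{HH}, and the statement itself would have to be changed. We do not treat nuclei or spin.
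\\

\noindent\textbf{Definition of the model}\\
The state space is $\cH:=\mathrm L^2(\R^{3N})\otimes\cF$, where $\cF$ is the symmetric Fock space over $\mathfrak h:=\mathrm L^2(\R^3;\mathbb C^3)$, with vacuum $\Omega$. The mass of the electron and the speed of light equal $1$. We write $p_j=-\i\nabla_{x_j}$, $x_{ij}=x_i-x_j$, $\jb{x}=(1+x^2)^{1/2}$, and
\[
H_f=\d\Gamma(|k|),\qquad P_f=\d\Gamma(k),\qquad N_f=\d\Gamma(1),\qquad y=\i\nabla_k .
\]
The vector potential is
\begin{equation}
A(x):=\int G(k)\big(e^{\i k\cdot x}a(k)+e^{-\i k\cdot x}a^*(k)\big)\,\d k,\qquad
G(k):=\frac{\kappa(k)}{\sqrt{2|k|}}\Big(1-\frac{k\otimes k}{|k|^2}\Big).
\end{equation}
The vector index of $a(k)$, and the matching index of $G(k)$, will not be displayed. We assume that
\begin{equation}\label{eq:kappa}
\kappa\in\mathrm C_0^\infty(\{|k|<\Lambda\};\R),\qquad \partial^\beta\kappa(0)=0\quad\text{for }|\beta|<r_0 .
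\end{equation}
Here $r_0\ge14$ is an absolute constant, which we do not compute. It is determined by the number of derivatives required in a few standard pseudodifferential estimates in three variables. An example is a smooth ultraviolet cutoff times $(k^2/(k^2+\sigma^2))^{r_0}$, with any $\sigma>0$.

For small $\alpha$, $H$ is self-adjoint on the domain of $\sum p_j^2+H_f$. Longitudinal photons are decoupled and are kept only so that $y$ acts on $\mathfrak h$. The operators in Theorems \ref{thm:AC} and \ref{thm:LAP} commute with the number of longitudinal photons and with permutations of the electrons. These theorems therefore hold for transverse photons and any statistics.

A single electron of total momentum $p$ is described by the operator
\begin{equation}
H_1(p):=\tfrac12v(p)^2+H_f,\qquad v(p):=p-P_f-\alpha^{\frac12}A(0),
\end{equation}
on $\cF$. Let $E(p):=\inf\sigma(H_1(p))$. For the momenta that occur below, $E(p)$ is a simple eigenvalue (Proposition \ref{prop:shell}). Let $\Psi_p$ be the normalized eigenvector with $\langle\Omega,\Psi_p\rangle>0$. The operator that supplies each electron with its photon cloud is $I:=I_1\cdots I_N$, where
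\begin{equation}\label{eq:I}
I_j:=\sum_{n\ge0}\frac1{n!}\int\prod_{l=1}^n\big(a^*(k_l)e^{-\i k_l\cdot x_j}\big)\,
\big\langle\Omega,a(k_1)\cdots a(k_n)\Psi_{p_j}\big\rangle\,\d k_1\cdots\d k_n .
\end{equation}
For $0<\Sigma<1/2$, the asymptotic Hamiltonian and state space are
\begin{equation}
K:=\sum_{j=1}^NE(p_j)+H_f,\qquad \cH_{\rm as}:=\Ran\one(K<\Sigma).
\end{equation}
With $v_j:=\nabla E(p_j)$, the asymptotic dynamics on $\cH_{\rm as}$, including Dollard's phase \cite{Do}, is
\begin{equation}
U(t):=\exp\Big(-\i tK-\i\alpha\sum_{i<j}\int_0^t\frac{\d s}{\jb{s(v_i-v_j)}}\Big).
\end{equation}

\noindent\textbf{Main results}
\begin{theorem}\label{thm:AC}
Assume \eqref{eq:kappa}, and let $N\ge1$ and $0<\Sigma<1/2$. There is $\alpha_0>0$ such that, for $0<\alpha\le\alpha_0$, the limits
\begin{equation}
\cW_\pm u:=\lim_{t\to\pm\infty}e^{\i tH}\,I\,U(t)u,\qquad u\in\cH_{\rm as},
\end{equation}
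exist and define unitary operators from $\cH_{\rm as}$ onto $\Ran\one(H<\Sigma)$. They satisfy $H\cW_\pm=\cW_\pm K$ and commute with the total momentum. In particular, the scattering operator $\cW_+^*\cW_-$ is unitary on $\cH_{\rm as}$.
\end{theorem}

The value $1/2$ is the energy at which a free electron reaches the speed of light. The main step toward Theorem \ref{thm:AC} is a resolvent estimate, which has the following consequence.

\begin{theorem}\label{thm:LAP}
Under the same assumptions, and for $N\ge2$,
\begin{equation}\label{eq:LAP}
\sup_{\Re z\le\Sigma,\ \Im z\ne0}\big\|\jb{x_{ij}}^{-1}(H-z)^{-1}\jb{x_{lm}}^{-1}\big\|\le\mathrm C\alpha^{-1}\qquad(i<j,\ l<m).
\end{equation}
The same bound holds for the fiber of $H$ at every total momentum. The spectrum of each fiber in $(-\infty,\Sigma)$ is purely absolutely continuous.
\end{theorem}

No weight is placed on the photons in \eqref{eq:LAP}, and no neighborhood of the threshold is excluded.
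\\

\noindent\textbf{Physical interpretation of the results}\\
By Theorem \ref{thm:AC}, every state $\psi$ of energy below $\Sigma$ satisfies $e^{-\i tH}\psi-IU(t)u\to0$ as $t\to\infty$, with $u=\cW_+^*\psi$. Thus the electrons acquire distinct asymptotic velocities, and the field around each of them relaxes to its ground state. To state this in terms of observables, let $\phi(f):=a^*(f)+a(f)$ and $f_x(k):=e^{-\i k\cdot x}f(k)$.

\begin{corollary}\label{cor:relax}
Let $\psi\in\Ran\one(H<\Sigma)$, $\psi_t=e^{-\i tH}\psi$, and let $\nu$ be the joint spectral measure of $(p_1,\dots,p_N)$ in $\cW_+^*\psi$. For $\xi\in\mathrm C_0^\infty(\R^{3N})$ and $f\in\mathrm C_0^\infty(\R^3\setminus\{0\};\mathbb C^3)$,
\[
\lim_{t\to\infty}\big\langle\psi_t,\xi(x/t)\,e^{\i\phi(f_{x_j})}\psi_t\big\rangle
=\int\xi\big(\nabla E(p_1),\dots,\nabla E(p_N)\big)\big\langle\Psi_{p_j},e^{\i\phi(f)}\Psi_{p_j}\big\rangle\,\d\nu .
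\]
\end{corollary}

This is the relaxation to the mass shell described in \cite{CFFS}, for $N$ electrons and the form factors \eqref{eq:kappa}.
\\

\noindent\textbf{Strategy of the proof}\\
We compare $H$ with a Hamiltonian $H_0$ in which dressed electrons repel each other and photons are free. Call an operator \emph{right-local} if it is small on states in which no electron has a photon or another electron near it. The defect $HI-IH_0$ is right-local. This is the information used in Cook's method. It does not give completeness, for which Kato's theory \cite{Ka} needs decay on \emph{both} sides of the perturbation.

The decay on the left is obtained as follows. We show that $I^*I-1$ is a right-local operator plus its adjoint. This allows us to correct $I$, by right-local terms only, to a unitary operator $\cU$. Then $W=\cU^*H\cU-H_0$ is both right-local and symmetric. At low energies, right-locality reads $W^2\le\epsilon^2D_2^2$ for a weight $D_2$ in position space. Operator monotonicity of the square root gives $|W|\le\epsilon D_2$, and this is a two-sided bound.

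It remains to prove a LAP for $H_0$ with the resulting weights. We use a bounded conjugate operator. Its commutator with $H_0$ is positive because the electrons repel each other and are slower than light. Finally, a monotone quantity built from the Legendre transform of $E$ takes us from $H_0$ to $U(t)$.

Several ingredients have a history. The identification operator $I$ is modeled on \cite{HS,DG}, and the bounds on the cloud come from iterated pull-through formulas as in \cite{Fr,DP}. Smoothness methods for weakly coupled and for repulsive $N$-body systems are due to Iorio and O'Carroll \cite{IO} and to Lavine \cite{La}. The extension of the photon frequency to the whole line follows \cite{JP,Ge}. Transforming a perturbation so that it annihilates the local vacuum is a familiar step for gapped spin systems \cite{BHM}. Lemma \ref{lm:legendre} is a version of the pseudoconformal law for non-quadratic dispersion.
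\\

\noindent\textbf{Organization of the paper}\\
Section \ref{sec:shell} contains the one-electron estimates, and Section \ref{sec:dressing} the construction of $\cU$. Theorem \ref{thm:LAP} is proven in Section \ref{sec:LAP}. Theorem \ref{thm:AC} and Corollary \ref{cor:relax} are proven in Section \ref{sec:wave}. Appendix \ref{app:tech} records some commutator bounds. Appendix \ref{app:massive} treats one electron and arbitrarily many massive photons.

We write $g:=\alpha^{1/2}$ and take $\alpha$ small throughout. The constants $\mathrm C,\mathrm c>0$ may depend on $N$, $\Sigma$ and $\kappa$. In Sections \ref{sec:shell}--\ref{sec:LAP} they are independent of $\alpha$.

\section{The dressed electron}\label{sec:shell}

Fix $\Sigma<\Sigma_1<\Sigma_2<1/2$ and $\sqrt{2\Sigma_2}<\rho_1<\rho_0<1$, and set
\begin{equation}
\mu(k):=N^{\frac12}\big(1-e^{-|k|}\big)^{-\frac12}.
\end{equation}

\begin{proposition}\label{prop:shell}
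For $|p|\le\rho_0$, $E(p)$ is a simple eigenvalue of $H_1(p)$. The vector $\Psi_p$ contains only transverse photons with $|k|\le\Lambda$, and
\begin{align}
&\big|\partial^\beta\big(E(p)-p^2/2\big)\big|\le\mathrm C\alpha, &&|\beta|<r_0,\label{eq:E}\\
&\big\|\Gamma(4\mu)\partial_p^\beta(\Psi_p-\Omega)\big\|\le\mathrm Cg,\qquad
\big\|\Gamma(4\mu)\partial^\beta_{p,k}a(k)\Psi_p\big\|\le\mathrm Cg|k|^4, &&|\beta|\le8.\label{eq:cloud}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: Resolvents.} For a unit vector $\psi$, the number $\langle\psi,2H_1(p)\psi\rangle^{1/2}$ is the norm of $(v(p)\psi,\sqrt{2H_f}\psi)$, so it is $1$-Lipschitz in $p$. Hence $\sqrt{2E}$ is $1$-Lipschitz, and $E(p-q)\ge E(p)-\sqrt{2E(p)}|q|$. Since $E(p)\le p^2/2+\mathrm C\alpha$, we get
\begin{equation}\label{eq:gap}
H_1(p-q)+s-E(p)\ge\mathrm cs\qquad\text{for }|p|\le\rho_0,\ s\ge|q| .
\end{equation}
Let $R(q,s)$ be the inverse of this operator, for $s>0$. Then
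\begin{equation}\label{eq:R}
\|R(q,s)\|\le\mathrm Cs^{-1},\qquad\|R(q,s)v(p-q)\|\le\mathrm Cs^{-1}(1+s)^{\frac12}.
\end{equation}
From $a(k)v(p)=v(p-k)a(k)-gG(k)$ and $G(k)k=0$ we obtain the pull-through formula
\begin{equation}\label{eq:pull}
a(k)H_1(p)=\big(H_1(p-k)+|k|\big)a(k)-gG(k)\cdot v(p-k).
\end{equation}

\emph{Step 2: Existence.} Step 1 applies equally to the model in which only photons with $|k|\ge\sigma$ are present. Let $\psi$ be a unit vector of that model with spectral support within $\delta$ of the bottom of the spectrum. Then \eqref{eq:R} and \eqref{eq:pull} give $\|N_f^{1/2}\psi\|\le\mathrm Cg+\mathrm C_\sigma\delta$, so that $|\langle\Omega,\psi\rangle|\ge1/2$ for small $\delta$. A weak limit point as $\delta\to0$ is a ground state. By \eqref{eq:gap}, it remains a ground state when non-interacting photons with $|k|<\sigma$ are added. The resulting operators converge to $H_1(p)$ in the norm resolvent sense as $\sigma\to0$. A second weak limit gives a non-zero ground state of $H_1(p)$.

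\emph{Step 3: Regularity in $p$.} By \eqref{eq:pull}, any ground state $\Psi$ solves
\[
\Psi=\langle\Omega,\Psi\rangle\Omega+Q_p\Psi,\qquad
Q_p:=gN_f^{-1}\int a^*(k)R(k,|k|)\,G(k)\cdot v(p-k)\,\d k .
\]
The map $u\mapsto N_f^{-1}\int a^*(k)u(k)\d k$ is a contraction from $\mathfrak h\otimes\cF$ to $\cF$, so $\|Q_p\|\le\mathrm Cg$. Hence the ground state is unique and proportional to $(1-Q_p)^{-1}\Omega$. Pairing the eigenvalue equation with $\Omega$ gives \eqref{eq:E} for $\beta=0$.

Suppose that $E-p^2/2=O(\alpha)$ in $\mathrm C^n$, where $n<r_0$. Each $p$-derivative of the integrand of $Q_p$ costs at most $\mathrm C/|k|$, and $|G(k)|\le\mathrm C|k|^{r_0-1/2}$. Therefore $Q_p=O(g)$ and $\Psi_p-\Omega=O(g)$ in $\mathrm C^n$. The identity
\[
(H_1(p)+1)(\Psi_p-\Omega)=(E(p)+1)(\Psi_p-\Omega)+(E(p)-H_1(p))\Omega
\]
gives the latter bound in the graph norm. Since $\Psi_p$ is continuous, the Feynman--Hellmann formula holds:
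\[
\nabla E(p)-p=-\langle\Psi_p-\Omega,P_f(\Psi_p-\Omega)\rangle-g\langle\Psi_p,A(0)\Psi_p\rangle .
\]
The right side is $O(\alpha)$ in $\mathrm C^n$. Induction proves \eqref{eq:E}.

\emph{Step 4: The cloud.} Put $\Psi^{(n)}=a(k_1)\cdots a(k_n)\Psi_p$, $q=\sum k_l$, $s=\sum|k_l|$ and $m=\min|k_l|$. Iterating the commutation relations gives
\[
\Psi^{(n)}=R(q,s)\Big(g\sum_lG(k_l)\cdot v(p-q)\Psi^{(n-1)}_{l}-g^2\sum_{l<l'}G(k_l)\cdot G(k_{l'})\Psi^{(n-2)}_{ll'}\Big),
\]
where subscripts mark omitted variables. By induction, $\Psi^{(n)}$ is transverse and vanishes unless all $|k_l|\le\Lambda$. Thus we may assume $s\le n\Lambda$. Each derivative of $R$, $Rv$ or $G$ with respect to $p$ or a $k_l$ costs at most $\mathrm C/m$. By \eqref{eq:R} and Leibniz' rule, for $n\ge1$ and $|\beta|\le8$,
\[
\|\partial^\beta\Psi^{(n)}\|\le c_n\,m^{-|\beta|}\prod_{l}g|k_l|^{r_0-\frac32},\qquad c_n\le\mathrm C\big(\sqrt n\,c_{n-1}+n\,c_{n-2}\big),
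\]
where $c_{-1}=0$ and $c_0=\mathrm C$. We have used $\sum_{l<l'}|k_l||k_{l'}|\le s^2$. Hence $c_n\le\mathrm C^n\sqrt{n!}$. The $n$-photon component of $\Psi_p$ is $(n!)^{-1/2}\langle\Omega,\Psi^{(n)}\rangle$. As $r_0\ge14$, its derivatives of order at most $8$ are bounded by $(\mathrm Cg)^n\prod|k_l|^4$. Summing over $n\ge1$, and using Step 3 for the vacuum component, we obtain \eqref{eq:cloud}.
\end{proof}

It is convenient to modify $E$ and $\Psi$ at large momenta. Let $\zeta\in\mathrm C_0^\infty(\{|p|<\rho_0\};[0,1])$ equal $1$ for $|p|\le\rho_1$. \emph{From now on, $E(p)$ stands for $\zeta(p)E(p)+(1-\zeta(p))p^2/2$, and $\Psi_p$ stands for $\Psi_{\zeta(p)p}$.} Both the old and the new $E$ are non-negative and exceed $\Sigma_2$ for $|p|>\rho_1$. For the old one this follows from the case $\alpha=0$ and the $O(g)$ relative form bound of the interaction. The objects in Theorem \ref{thm:AC} are therefore unchanged. Now \eqref{eq:cloud} holds for all $p$, and
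\begin{equation}
E(p)=p^2/2+\varepsilon(p),\qquad \varepsilon\text{ compactly supported},\qquad\|\varepsilon\|_{\mathrm C^{r_0-1}}\le\mathrm C\alpha .
\end{equation}

\section{The dressing transformation}\label{sec:dressing}

The comparison Hamiltonian is
\begin{equation}
H_0:=K+V=h+H_f,\qquad V:=\alpha\sum_{i<j}\jb{x_{ij}}^{-1},\qquad h:=\sum_jE(p_j)+V .
\end{equation}
We use non-negative weights $w$, $D_1$, $D_2$, defined by
\begin{gather}
w^2:=\sum_{i<j}\big(\jb{x_{ij}}^{-7}+\alpha\jb{x_{ij}}^{-2}\big),\\
D_1^2:=w^2+\sum_j\d\Gamma\big(\jb{y-x_j}^{-4}\big),\qquad
D_2^2:=w^4+\sum_j\d\Gamma\big(\jb{y-x_j}^{-8}\big).
\end{gather}
All three are multiplication operators in the positions of the electrons and photons. Pointwise comparison, Young's inequality and the operator inequality $|y|^{-1}\le\mathrm C|k|$ give
\begin{equation}\label{eq:weights}
D_2\le D_1^2,\qquad D_2\le\mathrm CD_1,\qquad\alpha\jb{x_{ij}}^{-3}\le\alpha^{\frac15}w^2,\qquad D_1^2\le\mathrm C(H_f+1).
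\end{equation}
Fix $\chi_0,\chi\in\mathrm C_0^\infty((-1,\Sigma_2);[0,1])$ with $\chi_0=1$ on $[0,\Sigma_1]$ and $\chi\chi_0=\chi_0$. When no argument is shown, these functions are evaluated at $K$. A function $\varphi\in\mathrm C_0^\infty(\R)$ is called \emph{admissible} if $\chi\varphi=\varphi$. Finally, let
\begin{equation}
\cC u:=\big(D_1u,\ (K+1)^{\frac12}(1-\chi_0)u\big)\in\cH\oplus\cH .
\end{equation}
The result of this section is the following.

\begin{theorem}\label{thm:dressing}
There is a unitary operator $\cU$ on $\cH$, mapping $D(K)$ onto itself, such that $W:=\cU^*H\cU-H_0$ satisfies
\begin{equation}\label{eq:twosided}
|\langle u,Wu'\rangle|\le\mathrm C\alpha^{\frac15}\|\cC u\|\,\|\cC u'\|,\qquad u,u'\in D(K).
\end{equation}
Moreover,
\begin{equation}\label{eq:U-I}
\|(\cU-I\chi_0)u\|\le\mathrm C\|\cC u\|,\qquad\|w\,\cU u\|\le\mathrm C\|\cC u\|.
\end{equation}
\end{theorem}

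To prove it, we first give each electron its own copy of the field. Let
\[
\widehat\cH:=\mathrm L^2(\R^{3N})\otimes\cF_0\otimes\cF_1\otimes\dots\otimes\cF_N,
\]
where $\cF_0=\cF$ holds the free photons. Operators on $\cF_l$ carry the index $l$, and $\widehat N:=\sum_{j\ge1}N_{f,j}$. Define an isometry $\Phi:\cH\to\widehat\cH$ by
\[
\Phi u:=\prod_je^{-\i x_j\cdot P_{f,j}}\,\big(u\otimes\Psi_{p_1}\otimes\dots\otimes\Psi_{p_N}\big),
\]
the tensor product being formed in the momentum representation of the electrons. We identify $\cF_0\otimes\dots\otimes\cF_N$ with the Fock space over $\mathfrak h^{N+1}$ and put $\Xi:=\Gamma(\iota)$, where $\iota(f_0,\dots,f_N)=\sum f_l$. Then $I=\Xi\Phi$, and
\begin{equation}\label{eq:Xi}
a(k)\Xi=\Xi\sum_{l=0}^Na_l(k),\qquad a^*(k)\Xi=\Xi\,a_l^*(k)\quad\text{for each }l .
\end{equation}

The operator $\Xi$ is unbounded. We control it with
\[
M:=e^{H_{f,0}/2}\otimes\Gamma(\mu)\otimes\dots\otimes\Gamma(\mu).
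\]
For $0\le\lambda\le1$, let $\gamma_\lambda$ be the $(N+1)\times(N+1)$ matrix with $1$ on the diagonal and $\lambda$ elsewhere. It is positive semidefinite, and $\gamma_1=\iota^*\iota$. If $d=\mathrm{diag}(e^{-|k|/2},\mu^{-1},\dots,\mu^{-1})$, then $d\gamma_\lambda d$ is positive semidefinite with trace $1$. Consequently
\begin{equation}\label{eq:M}
\|M^{-1}\Gamma(\gamma_\lambda)M^{-1}\|\le1,\qquad\|\Xi M^{-1}\|\le1 .
\end{equation}
On $\Ran\chi$ we have $H_f\le1$ and $|p_j|\le\rho_1$, and each cloud photon has $|k|\le\Lambda$. Powers of $\widehat N$ are absorbed by the factor $4$ in \eqref{eq:cloud}. Thus \eqref{eq:cloud} and \eqref{eq:M} give
\begin{equation}\label{eq:I-1}
\|(I-1)\one(H_f\le1)\|+\|(K+1)(I-1)\chi\|\le\mathrm Cg .
\end{equation}

Right-locality will always be read off from the next lemma.

\begin{lemma}\label{lm:local}
Let $X(k)$ be bounded operators, of class $\mathrm C^4$ in $k\neq0$ and zero for $|k|\ge\Lambda$, with $\|\partial^\beta X(k)\|\le\delta|k|^{4-|\beta|}$ for $|\beta|\le4$. Then
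\begin{align}
\Big\|\int X(k)e^{\i k\cdot x_j}a(k)u\,\d k\Big\|&\le\mathrm C\delta\|D_2u\|,\label{eq:type1}\\
\Big\|\int X(k)e^{\i k\cdot x_{ij}}u\,\d k\Big\|&\le\mathrm C\delta\|\jb{x_{ij}}^{-4}u\|.\label{eq:type2}
\end{align}
\end{lemma}

\begin{proof}
Write $e^{\i k\cdot x_j}a(k)u=(1-\Delta_k)^2\eta(k)$. Plancherel's theorem gives
\[
\int\|\eta(k)\|^2\,\d k=\langle u,\d\Gamma(\jb{y-x_j}^{-8})u\rangle .
\]
Integrate by parts and use the Cauchy--Schwarz inequality. The bounds on $X$ exclude a contribution from $k=0$. For \eqref{eq:type2}, use $e^{\i k\cdot x}=(1-\Delta_k)^2e^{\i k\cdot x}\jb{x}^{-4}$.
\end{proof}

To bring an operator into one of these two forms we use three rules. First,
\begin{equation}\label{eq:rules}
a_0(k)\Phi\varphi(K)=\Phi\varphi(K+|k|)a(k).
\end{equation}
Second, $a_j(k)\Phi=e^{-\i k\cdot x_j}\Phi_j(k)$, where $\Phi_j(k)$ is $\Phi$ with $\Psi_{p_j}$ replaced by $a(k)\Psi_{p_j}$. By \eqref{eq:cloud}, this supplies a factor $g|k|^4$. Third, a phase $e^{\pm\i k\cdot x_j}$ can be moved to the right through $\Phi$, $\Phi_l(k)$ and functions of $K$, at the price of shifting $p_j$ by $\mp k$. The $k$-derivatives of the shifted clouds are controlled by \eqref{eq:cloud}. Those of the shifted cutoffs are $O(|k|^{-|\beta|})$.

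\begin{lemma}\label{lm:defect}
For admissible $\varphi$,
\begin{equation}
\|(HI-IH_0)\varphi(K)u\|\le\mathrm C_\varphi\alpha^{\frac15}\|D_2u\|.
\end{equation}
\end{lemma}

\begin{proof}
Write $H=H'+V_C$, where $V_C$ is the Coulomb term in \eqref{eq:H}. On $\widehat\cH$ put
\[
\hat v_j:=p_j-gA_j(x_j),\qquad\widehat H:=\sum_j\tfrac12\hat v_j^2+\sum_{l=0}^NH_{f,l},\qquad
b_j:=\sum_{l\ne j}\int G(k)e^{\i k\cdot x_j}a_l(k)\,\d k,
\]
where the last sum includes $l=0$. The eigenvalue equation for $\Psi_p$ says that $\widehat H\Phi\varphi(K)=\Phi K\varphi(K)$. By \eqref{eq:Xi}, $(p_j-gA(x_j))\Xi=\Xi(\hat v_j-gb_j)$. Transversality gives $\hat v_j\cdot b_j=b_j\cdot\hat v_j$. Therefore
\begin{equation}\label{eq:defect}
(H'I-IK)\varphi(K)=g\sum_j\Xi\big(-\hat v_j+\tfrac g2b_j\big)\cdot b_j\Phi\varphi(K).
\end{equation}
Consider vectors $\eta$ with $H_{f,0}\le1$, with $|p_j+P_{f,j}|\le1+\Lambda$, and with cloud photons in $|k|\le\Lambda$. For these, \eqref{eq:M} and the usual bounds on $a$ and $a^*$ give
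\[
\|\Xi(-\hat v_j+\tfrac g2b_j)\eta\|\le\mathrm C\|2^{\widehat N}M\eta\| .
\]
Now expand the last factor $b_j$ in \eqref{eq:defect} and apply the three rules. The term $l=0$ has the form \eqref{eq:type1} with $\delta\le\mathrm Cg$. The terms $l\ge1$ have the form \eqref{eq:type2} with $\delta\le\mathrm C\alpha$. By \eqref{eq:weights}, all of them obey the claimed bound.

It remains to treat $V_CI-IV=\Xi[V,\Phi]+\Xi(V_C-V)\Phi$. The phases in $\Phi$ commute with the potentials. The function $p\mapsto\Psi_p$ is constant outside a ball. By \eqref{eq:cloud}, it equals this constant plus $\int e^{\i s\cdot p}\check\Psi(s)\d s$, where $\|\Gamma(\mu)\check\Psi(s)\|\le\mathrm Cg\jb{s}^{-8}$. Since
\begin{equation}\label{eq:shiftV}
\big|\jb{x+s}^{-1}-\jb{x}^{-1}\big|\le\mathrm C|s|\jb{s}^2\jb{x}^{-2},
\end{equation}
the commutator contributes at most $\mathrm Cg\alpha\sum_{i<j}\|\jb{x_{ij}}^{-2}\varphi(K)u\|$. For the second term, Hardy's inequality gives
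\[
\big\|\big(|x_{ij}|^{-1}-\jb{x_{ij}}^{-1}\big)\eta\big\|\le\mathrm C\|\jb{x_{ij}}^{-3}\eta\|+\mathrm C\|\jb{x_{ij}}^{-3}p_i\eta\|.
\]
We apply this to $\eta=M(\varphi(K)u\otimes\Psi_{p_1}\otimes\dots\otimes\Psi_{p_N})$. By Lemma \ref{lm:comm}(a), the two terms together are bounded by
\[
\mathrm Cg\|w^2u\|+\mathrm C\alpha\sum_{i<j}\|\jb{x_{ij}}^{-3}u\|\le\mathrm C\alpha^{\frac15}\|D_2u\| .\qedhere
\]
\end{proof}

\begin{lemma}\label{lm:gram}
There is a bounded operator $Y$ with $(I\chi)^*I\chi=\chi^2+Y+Y^*$ and $\|Y\|\le\mathrm Cg$, such that $Y$ and $Y^*$ map into $\Ran\one(K\le1)$, and
\begin{equation}
\|Y\varphi(K)u\|\le\mathrm C_\varphi\alpha^{\frac15}\|D_2u\|\qquad\text{for admissible }\varphi .
\end{equation}
\end{lemma}

\begin{proof}
We have $\Xi^*\Xi=\Gamma(\gamma_1)$, $\Gamma(\gamma_0)=1$ and $\Phi^*\Phi=1$, and
\[
\partial_\lambda\Gamma(\gamma_\lambda)=\sum_{j\ne l}\int a_j^*(k)\Gamma(\gamma_\lambda)a_l(k)\,\d k .
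\]
The stated identity therefore holds with
\[
Y:=\sum_{0\le l<j\le N}\int_0^1\d\lambda\int\big(a_j(k)\Phi\chi\big)^*\,\Gamma(\gamma_\lambda)\,a_l(k)\Phi\chi\,\d k .
\]
In each term $j\ge1$, so the left factor annihilates a cloud photon. Use \eqref{eq:M} and the three rules. In $Y\varphi(K)$, the terms $l=0$ have the form \eqref{eq:type1} with $\delta\le\mathrm Cg$, and the others have the form \eqref{eq:type2} with $\delta\le\mathrm C\alpha$. The same is true of $Y$ itself. Since $D_2$ is bounded on $\Ran\one(K\le1)$, this also gives $\|Y\|\le\mathrm Cg$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dressing}]
Put
\[
J:=1+(I-1)\chi,\qquad Z:=Y+\big((I-1)\chi\big)^*(1-\chi).
\]
By \eqref{eq:I-1} and Lemma \ref{lm:gram}, the operators $J-1$, $Z$ and their adjoints map $\cH$ into $D(K)$ with norm $O(g)$, and
\[
J^*J=1+Z+Z^*=(1+Z)^*(1+Z)-Z^*Z .
\]
With $Q:=Z(1+Z)^{-1}$, define
\begin{equation}
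\cU:=J(1+Z)^{-1}(1-Q^*Q)^{-\frac12}.
\end{equation}
This operator is isometric and invertible, hence unitary. Expanding the last two factors gives $\cU=J(1+XZ)$, where $X$ is a power series in $Z$ and $Z^*$ that converges both on $\cH$ and on $D(K)$. In particular, $\cU-1$ and $\cU^*-1$ map $\cH$ into $D(K)$ with norm $O(g)$. Since $\|(H-H_0)(K+1)^{-1}\|\le\mathrm Cg$, it follows that
\begin{equation}\label{eq:Wrel}
\|W(K+1)^{-1}\|\le\mathrm Cg .
\end{equation}

For admissible $\varphi$ we have $Z\varphi(K)=Y\varphi(K)$, and hence
\begin{equation}\label{eq:Uphi}
\cU\varphi(K)=I\varphi(K)+JXY\varphi(K).
\end{equation}
Insert $H_0\chi_0=K\chi_0+\chi_0V+[V,\chi_0]$ and use \eqref{eq:Uphi}. This gives
\begin{align*}
\cU W\chi_0={}&(HI-IH_0)\chi_0+HJXY\chi_0\\
&-JXY(K\chi_0+\chi_0V)-(\cU-I)[V,\chi_0].
\end{align*}
The first term is covered by Lemma \ref{lm:defect}. The next two are covered by Lemma \ref{lm:gram}, because $HJX$ is bounded on $\Ran\one(K\le1)$ and $V$ is bounded and commutes with $D_2$. The commutator $[V,\chi_0]$ maps into $\Ran\one(H_f\le1)$, where $\cU-I=O(g)$, and it is estimated in Lemma \ref{lm:comm}(c). We conclude that
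\begin{equation}\label{eq:onesided}
\|W\chi_0u\|\le\mathrm C\alpha^{\frac15}\|D_2u\| .
\end{equation}

The operator $S:=\chi_0W\chi_0$ is bounded and self-adjoint, and \eqref{eq:onesided} gives $S^2\le\mathrm C\alpha^{2/5}D_2^2$. The square root is operator monotone, so by \eqref{eq:weights},
\[
|S|\le\mathrm C\alpha^{\frac15}D_2\le\mathrm C\alpha^{\frac15}D_1^2 .
\]
Therefore $|\langle u,Su'\rangle|\le\||S|^{1/2}u\|\,\||S|^{1/2}u'\|\le\mathrm C\alpha^{1/5}\|D_1u\|\|D_1u'\|$. The block $(1-\chi_0)W\chi_0$ and its adjoint are bounded by means of \eqref{eq:onesided} and $D_2\le\mathrm CD_1$. For the block $(1-\chi_0)W(1-\chi_0)$, note that \eqref{eq:Wrel} and interpolation give $\|(K+1)^{-1/2}W(K+1)^{-1/2}\|\le\mathrm Cg$. This proves \eqref{eq:twosided}.

By \eqref{eq:Uphi}, $\cU-I\chi_0=JXY\chi_0+\cU(1-\chi_0)$, which gives the first bound in \eqref{eq:U-I}. The second follows from the first and from $\|wI\chi_0u\|\le\mathrm C\|wu\|$, a consequence of \eqref{eq:M} and Lemma \ref{lm:comm}(a).
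\end{proof}

\section{Limiting absorption principle}\label{sec:LAP}

The main estimate of this section is the following.

\begin{theorem}\label{thm:free}
For $\Re z\le\Sigma$ and $\Im z\ne0$, we have $\|\cC(H_0-z)^{-1}\cC^*\|\le\mathrm C$, uniformly in $z$ and $\alpha$.
\end{theorem}

We first derive its consequences for $H$. Let $\widetilde H:=\cU^*H\cU$. By \eqref{eq:twosided}, $\widetilde H-H_0=\cC^*F\cC$ as forms, with $\|F\|\le\mathrm C\alpha^{1/5}$. By \eqref{eq:weights}, $\cC$ is bounded on the common form domain. The second resolvent equation and Theorem \ref{thm:free} then give, for small $\alpha$,
\begin{equation}\label{eq:LAPtilde}
\sup_{\Re z\le\Sigma,\ \Im z\ne0}\big\|\cC(\widetilde H-z)^{-1}\cC^*\big\|\le\mathrm C .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:LAP}]
By \eqref{eq:U-I} and \eqref{eq:LAPtilde}, $\|w(H-z)^{-1}w\|\le\mathrm C$. This implies \eqref{eq:LAP}, because $\alpha\jb{x_{ij}}^{-2}\le w^2$. The weights are translation invariant, so for each $z$ the bound holds in almost every fiber. The resolvent of the fiber operator is norm continuous in the total momentum, so it holds in every fiber. The weights have dense range, and absolute continuity follows from \cite[Theorem XIII.19]{RS}.
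\end{proof}

For the proof of Theorem \ref{thm:free} we describe a photon by its direction $n$ and the position $\tau$ of its wave front. Let $\mathfrak g:=\mathrm L^2(\R\times S^2;\mathbb C^3)$, with variables $(\sigma,n)$, and let $\tau:=\i\partial_\sigma$. The isometry
\[
\mathcal R:\mathfrak h\to\mathfrak g,\qquad(\mathcal Rf)(\sigma,n):=\one(\sigma>0)\,\sigma f(\sigma n),
\]
intertwines $\omega:=|k|$ with $\sigma$, and it turns a translation by $x$ into a shift of $\tau$ by $n\cdot x$. On $\mathrm L^2(\R^{3N})\otimes\mathfrak g^{\otimes m}$ we put
\[
h_m:=h+\sum_{l=1}^m\sigma_l,\qquad\varrho_{lj}:=\big\langle(\tau_l-n_l\cdot x_j)/\ell\big\rangle^{-\frac34},\qquad w_m^2:=w^2+\sum_{l,j}\varrho_{lj}^2 ,
\]
where $\ell$ is a large constant.

\begin{lemma}\label{lm:mourre}
For $m\le2$ and real admissible $\varphi$,
\[
\sup_{\Im z\ne0}\big\|w_m\varphi(h)(h_m-z)^{-1}w_m\big\|\le\mathrm C_\varphi .
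\]
\end{lemma}

\begin{proof}
Let $f(x)=\jb{x}$ and $v_{ij}=v_i-v_j$, and let $\theta$ be a primitive of $\jb{\,\cdot\,/\ell}^{-3/2}$. The function $\theta$ is bounded. Our conjugate operator is
\[
B:=\sum_{i<j}B_{ij}+\sum_{l,j}\theta(\tau_l-n_l\cdot x_j),\qquad B_{ij}:=\tfrac12\big\{v_{ij},\nabla f(x_{ij})\big\}.
\]
We claim that
\begin{equation}\label{eq:mourre}
\langle u,\i[h_m,B]u\rangle\ge\mathrm c\|w_mu\|^2\qquad\text{if }u\in D(h_m),\ u=\chi(h)u .
\end{equation}
In checking this, we write $\varepsilon(p)=\int e^{\i s\cdot p}\check\varepsilon(s)\d s$. All the moments of $|\check\varepsilon|$ that occur are $O(\alpha)$, and translations change the weights by at most a power of $\jb{s}$.

\emph{Kinetic terms.} Let $T=\sum E(p_j)$. Fix a pair and drop its indices; below, $a,b$ label components and $f_a=\partial_af$. Then
\[
\i[T,f_b]=\tfrac12\{v_a,f_{ab}\}+R_b .
\]
Only $\varepsilon$ contributes to $R_b$. For a translation by $s$, this remainder is the error of the trapezoidal rule, which is bounded by $|s|^3$ times fourth derivatives of $f$. Thus $\|\jb{x}^{3/2}R_b\jb{x}^{3/2}\|\le\mathrm C\alpha$. Since the $v_a$ commute,
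\[
\i[T,B_{ij}]=v_af_{ab}v_b+\tfrac14\big[v_a,[v_b,f_{ab}]\big]+\tfrac12\{v_b,R_b\}.
\]
The first term is non-negative because $f$ is convex. In the second, the part $p_i-p_j$ of $v$ gives $-\Delta^2f=15\jb{x}^{-7}$. The parts containing $\nabla\varepsilon$ involve second differences of $f_{ab}$ and obey the same bound as $R_b$. By Lemma \ref{lm:comm}(a), $\|\jb{x}^{-3/2}vu\|\le\mathrm C\|\jb{x}^{-3/2}u\|$. Hence
\[
\langle u,\i[T,B_{ij}]u\rangle\ge\big\langle u,\big(15\jb{x_{ij}}^{-7}-\mathrm C\alpha\jb{x_{ij}}^{-3}\big)u\big\rangle .
\]

\emph{Coulomb terms.} If $v_j$ is replaced by $p_j$, then $\i[V,\sum B_{ij}]$ becomes
\[
\alpha\sum_{i<j}\jb{x_{ij}}^{-3}x_{ij}\cdot\Big(2\nabla f(x_{ij})+\sum_{q\ne i,j}\big(\nabla f(x_i-x_q)-\nabla f(x_j-x_q)\big)\Big).
\]
The sum over $q$ contributes a non-negative amount, by convexity. So this expression is at least $2\alpha\sum_{i<j}(\jb{x_{ij}}^{-2}-\jb{x_{ij}}^{-4})$. By \eqref{eq:shiftV}, the terms with $\nabla\varepsilon$ have expectation $O(\alpha)\|wu\|^2$. With \eqref{eq:weights}, we find $\langle u,\i[h,\sum B_{ij}]u\rangle\ge\|wu\|^2$ for small $\alpha$.

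\emph{Photon terms.} With $\varrho=\varrho_{lj}$,
\[
\i\big[h_m,\theta(\tau_l-n_l\cdot x_j)\big]=\varrho(1-n_l\cdot p_j)\varrho+\i[\varepsilon(p_j),\theta].
\]
The last term has expectation $O(\alpha)\|\varrho u\|^2$, uniformly in $\ell\ge1$. Next,
\[
\varrho u=\chi(h)\varrho u+\varrho\,[\chi(h),\varrho^{-1}]\,\varrho u .
\]
We have $\||p_j|\chi(h)\|\le\rho_1$ because $V\ge0$, and the first two derivatives of $\varrho^{-1}$ are $O(1/\ell)$. Lemma \ref{lm:comm}(b) gives $\|n_l\cdot p_j\varrho u\|\le(\rho_1+\mathrm C/\ell)\|\varrho u\|$. Since $\rho_1<1$, the expectation of the commutator is at least $\mathrm c\|\varrho u\|^2$ once $\ell$ is fixed large enough. This proves \eqref{eq:mourre}.

Now take $u=\varphi(h)(h_m-z)^{-1}w_m\eta$. By Lemma \ref{lm:comm}(a),(b), the operators $\varphi(h)$ and $B\chi(h)$ are bounded, both in the usual norm and in the norm $\|w_m\cdot\|$. Hence
\[
|\langle(h_m-z)u,Bu\rangle|+|\langle(h_m-z)u,u\rangle|\le\mathrm C\|\eta\|\,\|w_mu\| .
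\]
The second term on the left dominates $|\Im z|\|u\|^2$. By \eqref{eq:mourre},
\[
\mathrm c\|w_mu\|^2\le2|\langle(h_m-z)u,Bu\rangle|+2|\Im z|\,|\langle u,Bu\rangle|\le\mathrm C\|\eta\|\,\|w_mu\| .\qedhere
\]
\end{proof}

\begin{lemma}\label{lm:few}
Let $m\le2$, and let $X,X'$ be any two of the operators $w$ and $\jb{y_l-x_j}^{-2}\omega_l^{-\nu}$, $\nu\in\{0,\frac12\}$, on $\mathrm L^2(\R^{3N})\otimes\mathfrak h^{\otimes m}$. Then
\[
\sup_{\Re z\le\Sigma,\ \Im z\ne0}\big\|X(h+\omega_1+\dots+\omega_m-z)^{-1}X'^*\big\|\le\mathrm C .
\]
\end{lemma}

\begin{proof}
The operators $X,X'$ are bounded. Since $h$ and the $\omega_l$ are non-negative and commute, inserting $\chi_0(h)$ or $\chi_0(\omega_l)$ next to the resolvent changes it by a uniformly bounded operator. We insert $\chi_0(h)$, and one factor $\chi_0(\omega_l)$ for each photon weight. By Lemma \ref{lm:mourre} and translation covariance, it remains to show that
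\begin{equation}\label{eq:radon}
\jb{\tau}^{\frac34}\mathcal R\,\chi_0(\omega)\,\omega^{-\nu}\jb{y}^{-2}\quad\text{is bounded.}
\end{equation}
Let $f$ be a unit vector in the Sobolev space $\mathrm H^2(\R^3_k)$. Consider the function
\[
F(\sigma):=\one(\sigma>0)\chi_0(\sigma)\sigma^{1-\nu}f(\sigma\,\cdot)\in\mathrm L^2(S^2).
\]
It is continuous and supported in $[0,1]$, and
\[
\|F'(\sigma)\|\le\mathrm C\sigma^{-\frac12}\|f\|_\infty+\mathrm C\|\nabla f(\sigma\,\cdot)\|_{\mathrm L^2(S^2)} .
\]
The inequalities of Sobolev and Hardy bound $F$ and $F'$ in $\mathrm L^{3/2}$. By Hausdorff--Young, $\jb{\tau}\widehat F$ is bounded in $\mathrm L^3$. As $\jb{\tau}^{-1/4}\in\mathrm L^6$, H\"older's inequality gives \eqref{eq:radon}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Write $R_0=(H_0-z)^{-1}$. Let $\mathbf a:u\mapsto a(\cdot)u\in\mathfrak h\otimes\cH$, and set $\mathbf b_j=\jb{y-x_j}^{-2}\mathbf a$. Then $D_1^2=w^2+\sum\mathbf b_j^*\mathbf b_j$. To bound $D_1R_0D_1$, it suffices to bound $wR_0w$, $\mathbf b_jR_0w$ and $\mathbf b_jR_0\mathbf b_l^*$.

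We may multiply each of these on both sides by $\Pi:=\one(H_f\le1)$. Indeed, this does not affect the contribution of $R_0\chi_0(H_0)$, and that of $R_0(1-\chi_0(H_0))$ is bounded by \eqref{eq:weights}. The commutation relations give
\begin{align*}
\mathbf aR_0&=(H_0+\omega_1-z)^{-1}\mathbf a,\\
\mathbf aR_0\mathbf a^*&=(H_0+\omega_1-z)^{-1}+\mathbf a_2^*(H_0+\omega_1+\omega_2-z)^{-1}\mathbf a_1 .
\end{align*}
In the last term, $\mathbf a_1$ takes the outgoing photon $1$ out of Fock space, and $\mathbf a_2^*$ puts the incoming photon $2$ into it. The operator $\omega^{1/2}\mathbf a\Pi$ is a contraction. The operator $H_f$ in the remaining resolvents commutes with the weights and only lowers $\Re z$. All terms are therefore bounded by Lemma \ref{lm:few}, and $\|D_1R_0D_1\|\le\mathrm C$.

On $\Ran(1-\chi_0)$ we have $\Re(H_0-z)\ge\mathrm c(K+1)$ as forms. If $u=R_0\eta$, then $(H_0-z)(1-\chi_0)u=(1-\chi_0)\eta-[V,\chi_0]u$. By Lemma \ref{lm:comm}(c),
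\[
\|(K+1)^{\frac12}(1-\chi_0)R_0\eta\|\le\mathrm C\|(K+1)^{-\frac12}\eta\|+\mathrm C\|D_1R_0\eta\| .
\]
Taking $\eta\in\Ran D_1$ bounds one off-diagonal entry of $\cC R_0\cC^*$. The other is its adjoint at $\bar z$. A second use of the inequality bounds the remaining diagonal entry.
\end{proof}

\section{Wave operators}\label{sec:wave}

In this section $\alpha$ is fixed. We first treat the electrons alone. Let $T=\sum E(p_j)$ and
\[
S_t(p):=tT+\alpha\sum_{i<j}\int_0^t\jb{sv_{ij}}^{-1}\d s,\qquad\text{so that}\quad U(t)=e^{-\i S_t}e^{-\i tH_f}.
\]

\begin{proposition}\label{prop:dollard}
The strong limits $w_\pm:=\lim_{t\to\pm\infty}e^{\i th}e^{-\i S_t}$ exist on $\mathrm L^2(\R^{3N})$. They satisfy $hw_\pm=w_\pm T$, and their ranges contain $\Ran\one(h<\Sigma)$.
\end{proposition}

Before proving this, we complete the proofs of the main results.

\begin{proof}[Proof of Theorem \ref{thm:AC}]
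We use the theorem of Kato and Lavine \cite[Theorems XIII.30, XIII.31]{RS}, in the following form. Suppose that $\widetilde H-H_0=\cC^*F\cC$, where $F$ is bounded and $\cC$ is bounded relative to both operators. Suppose also that $\cC(H_0-z)^{-1}\cC^*$ and $\cC(\widetilde H-z)^{-1}\cC^*$ are uniformly bounded for non-real $z$ with $\Re z$ in a bounded open interval $\Delta$. Then the strong limits
\[
\widetilde\cW_\pm:=\lim_{t\to\pm\infty}e^{\i t\widetilde H}e^{-\i tH_0}\one_\Delta(H_0)
\]
exist and map $\Ran\one_\Delta(H_0)$ unitarily onto $\Ran\one_\Delta(\widetilde H)$. Moreover, $\|\cC e^{-\i tH_0}\eta\|$ is square integrable in $t$ for $\eta\in\Ran\one_\Delta(H_0)$.

By Theorem \ref{thm:free} and \eqref{eq:LAPtilde}, this applies with $\Delta=(-1,\Sigma)$. The function $\|\cC e^{-\i tH_0}\eta\|$ is also uniformly continuous, so it tends to $0$.

By Proposition \ref{prop:dollard} and $H_f\ge0$, $w_\pm$ maps $\cH_{\rm as}$ unitarily onto $\Ran\one_\Delta(H_0)$. Let $u\in\cH_{\rm as}$ and $\eta=w_\pm u$. Since $I\chi_0$ is bounded, \eqref{eq:U-I} gives
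\[
IU(t)u=I\chi_0U(t)u=I\chi_0e^{-\i tH_0}\eta+o(1)=\cU e^{-\i tH_0}\eta+o(1).
\]
Thus $\cW_\pm$ exists and equals $\cU\widetilde\cW_\pm w_\pm$. This is a unitary map onto $\Ran\one(H<\Sigma)$ which intertwines $K$ and $H$. It commutes with translations because $H$, $I$ and $U(t)$ do.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:relax}]
Let $u_t=U(t)\cW_+^*\psi$, so that $\psi_t=\Xi\Phi u_t+o(1)$. By the preceding proof and \eqref{eq:weights}, $D_2u_t\to0$. The Fourier representation of $\Psi_p$ gives $\|M[\xi(x/t),\Phi]\one(H_f\le1)\|=O(1/t)$. Also, $(\xi(x/t)-\xi(v))u_t\to0$, since $\nabla S_t/t\to v$. Hence $\bar\xi(x/t)\psi_t=\Xi\Phi u_t'+o(1)$, where $u_t'=\bar\xi(v)u_t$ and again $D_2u_t'\to0$.

By \eqref{eq:Xi}, $e^{\i\phi(f_{x_j})}\Xi\Phi=\Xi e^{\i b}\Phi'$. Here $b=\sum_{l\ne j}a_l(f_{x_j})$, and $\Phi'$ is $\Phi$ with $\Psi_{p_j}$ replaced by $e^{\i\phi(f)}\Psi_{p_j}$. Normal ordering shows that $\Gamma(3\mu)e^{\i\phi(f)}\Gamma(4\mu)^{-1}$ is bounded. So the new cloud satisfies \eqref{eq:cloud}, with $3\mu$ in place of $4\mu$, without the factor $g$, and with a larger $\Lambda$ if necessary. Write $e^{\i b}-1=\i\int_0^1e^{\i sb}b\,\d s$. The proof of Lemma \ref{lm:defect} then gives $\|\Xi(e^{\i b}-1)\Phi'u_t\|\le\mathrm C\|D_2u_t\|$, and that of Lemma \ref{lm:gram} gives
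\[
\big|\langle\Xi\Phi u_t',\Xi\Phi'u_t\rangle-\langle\Phi u_t',\Phi'u_t\rangle\big|\le\mathrm C\big(\|D_2u_t\|+\|D_2u_t'\|\big).
\]
Finally, $\Phi^*\Phi'$ is multiplication by $\langle\Psi_{p_j},e^{\i\phi(f)}\Psi_{p_j}\rangle$.
\end{proof}

We turn to Proposition \ref{prop:dollard}. Complex conjugation reverses time and replaces $E(p)$ by $E(-p)$, which has the same properties. So it suffices to consider $t\to+\infty$. Let $\psi=\chi_0(h)\psi'$ with $\psi'$ a Schwartz function, and let $\psi_t=e^{-\i th}\psi$. Lemma \ref{lm:mourre}, with $m=0$ and $\varphi=\chi_0^2$, shows that $w\chi_0(h)$ is $h$-smooth. Hence
\begin{equation}\label{eq:smooth}
\int_0^\infty\|\jb{x_{ij}}^{-1}\psi_t\|^2\,\d t<\infty .
\end{equation}

\begin{lemma}\label{lm:legendre}
Let $Z_j:=v_j-x_j/t$. Then, for each $j$,
\[
\sup_{t\ge1}\ t\big(\|Z_j\psi_t\|^2+\langle\psi_t,V\psi_t\rangle\big)<\infty,\qquad\int_1^\infty\|Z_j\psi_t\|^2\,\d t<\infty .
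\]
\end{lemma}

\begin{proof}
Let $L$ be the Legendre transform of the uniformly convex function $E$. Then $L(q)-q^2/2$ has compact support and is $O(\alpha)$ together with its derivatives. With $v=\nabla E(p)$, consider the symbols
\[
s_1(q,p):=L(q)-q\cdot p+E(p),\qquad s_2(q,p):=L(v)-L(q)-\nabla L(q)\cdot(v-q).
\]
Both are Taylor remainders of $L$. They have the form $(v-q)\cdot b(q,p)(v-q)$, where the symmetric matrix $b-\frac12$ is $O(\alpha)$ together with its derivatives.

We use the Weyl calculus in the variables $(x_j/t,p_j)$, with semiclassical parameter $1/t$ and order function $\jb{v-q}$; see \cite[Chapter 4]{Zw}. The operator $Z_j\cdot b^{\rm w}Z_j$ is symmetric, so the imaginary first-order term in its symbol vanishes. Thus $s_1^{\rm w}$ and $s_2^{\rm w}$ differ from operators of this form by at most $\mathrm Ct^{-2}(1+Z_j^2)$. Since $b^{\rm w}=\frac12+O(\alpha)$, we have for large $t$
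\begin{equation}\label{eq:garding}
s_1^{\rm w},\ s_2^{\rm w}\ge\tfrac14Z_j^2-\mathrm Ct^{-2}.
\end{equation}

Define
\[
\Theta_t:=\sum_j\Big(tL(x_j/t)-\tfrac12\{x_j,p_j\}\Big)+th=t\sum_js_1^{\rm w}(x_j/t,p_j)+tV .
\]
We have $\i[E(p),tL(x/t)]=(v\cdot\nabla L(q))^{\rm w}+O(t^{-2})$ and $p\cdot v-E(p)=L(v)$. Therefore
\[
\partial_t\Theta_t+\i[h,\Theta_t]=-\sum_js_2^{\rm w}(x_j/t,p_j)+(V+x\cdot\nabla V)+O(t^{-2}).
\]
Here $V+x\cdot\nabla V=\alpha\sum\jb{x_{ij}}^{-3}$, whose expectation in $\psi_t$ is integrable by \eqref{eq:smooth}. Integrate in $t$ and apply \eqref{eq:garding} to both sides.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dollard}]
Let $\mathcal O\subset\R^{3N}$ be the set of pairwise distinct momenta. On $\mathcal O$ the velocities are distinct as well.

\emph{Existence.} This is Dollard's argument. If $\hat\eta\in\mathrm C_0^\infty(\mathcal O)$, then $(x-tv)^\beta e^{-\i S_t}\eta=O(\log^{|\beta|}t)$ for $|\beta|\le4$. This implies $\|(V(x)-V(tv))e^{-\i S_t}\eta\|=O(t^{-2}\log t)$, and Cook's method applies. Intertwining follows from $S_{t+s}-S_t\to sT$ on $\mathcal O$.

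\emph{Completeness.} Let $\vartheta,\vartheta'\in\mathrm C_0^\infty(\mathcal O;\R)$ with $\vartheta'\vartheta=\vartheta$. We show that $e^{\i S_t}\vartheta(p)\psi_t$ converges. For $\eta\in\mathrm L^2$ put $\eta_t=e^{-\i S_t}\vartheta(p)\eta$. First,
\begin{equation}\label{eq:smoothD}
\int_1^\infty\|\jb{x_{ij}}^{-1}\eta_t\|^2\,\d t\le\mathrm C\|\eta\|^2 .
\end{equation}
To see this, we may assume by a partition of unity that $n\cdot v_{ij}\ge\mathrm c$ near the support of $\vartheta$, for a fixed unit vector $n$. There, $\partial_tS_t=T+O(1/t)$ together with its derivatives. As for the photon terms in Lemma \ref{lm:mourre}, it follows that for large $\ell$ and $t$,
\[
\frac{\d}{\d t}\big\langle\eta_t,\arctan(n\cdot x_{ij}/\ell)\eta_t\big\rangle\ge\frac{\mathrm c}{2\ell}\big\|\jb{n\cdot x_{ij}/\ell}^{-1}\eta_t\big\|^2 .
\]
Integration gives \eqref{eq:smoothD}.

Next, with $x=x_{ij}$ and $v=v_{ij}$, we have the identity of symbols
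\[
\jb{tv}^{-1}-\jb{x}^{-1}=\jb{x}^{-1}\,b_t\cdot(x/t-v),\qquad b_t:=\frac{t\,(x+tv)}{\jb{tv}\,(\jb{x}+\jb{tv})} .
\]
On the support of $\vartheta'$, $|\partial_x^\beta\partial_p^{\beta'}b_t|\le\mathrm C\jb{x}^{-|\beta|}$, uniformly in $t\ge1$. Quantize in the three variables $x$, with momenta to the left and the other momenta as parameters. The composition formula gives
\[
\vartheta'(p)\big(\jb{tv}^{-1}-\jb{x}^{-1}\big)=\jb{x}^{-1}F_t\cdot(x/t-v)+\jb{x}^{-1}F_t'\jb{x}^{-1},
\]
with $F_t$ and $F_t'$ uniformly bounded. Consequently
\[
\Big|\frac{\d}{\d t}\langle\eta_t,\psi_t\rangle\Big|\le\mathrm C\sum_{i<j}\|\jb{x_{ij}}^{-1}\eta_t\|\,\Big(\|(Z_i-Z_j)\psi_t\|+\|\jb{x_{ij}}^{-1}\psi_t\|\Big).
\]
By \eqref{eq:smooth}, \eqref{eq:smoothD} and Lemma \ref{lm:legendre}, the integral of the right side over $[t_0,\infty)$ is $o(1)\|\eta\|$ as $t_0\to\infty$. Hence $e^{\i S_t}\vartheta(p)\psi_t$ converges in norm.

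It remains to remove $\vartheta$. The bound on $t\langle\psi_t,V\psi_t\rangle$ gives
\[
\limsup_{t\to\infty}\|\one(|x_{ij}|\le\delta t)\psi_t\|^2\le\mathrm C\delta .
\]
Moreover, $Z_j\psi_t\to0$ and $[v_{ij},x_{ij}/t]=O(1/t)$. By Fourier transformation, $(\xi(v_{ij})-\xi(x_{ij}/t))\psi_t\to0$ for $\xi\in\mathrm C_0^\infty(\R^3)$. So the same bound holds for $\one(|v_{ij}|\le\delta/2)$. Large momenta are controlled by the energy. We can therefore choose $\vartheta$ so that $\limsup_t\|(1-\vartheta(p))\psi_t\|$ is arbitrarily small.

It follows that $e^{\i S_t}\psi_t$ converges, which means that $\psi\in\Ran w_+$. The closure of the set of such $\psi$ contains $\Ran\one(h<\Sigma)$.
\end{proof}

\appendix

\section{Commutator estimates}\label{app:tech}

\begin{lemma}\label{lm:comm}
Let $\varphi\in\mathrm C_0^\infty(\R)$. The following bounds are uniform in $\alpha$.
\begin{itemize}
\item[(a)] Let $Q$ be one of $\varphi(K)$, $p_l\varphi(K)$, $\varphi(h)$, $p_l\varphi(h)$, $\nabla\varepsilon(p_l)$, or the vector-valued multiplier $\bigotimes_j\Gamma(\mu)\Psi_{p_j}$. Then $\|\jb{x_{ij}}^{s}Q\jb{x_{ij}}^{-s}\|\le\mathrm C$ for $|s|\le4$.
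\item[(b)] If $|\nabla F|+|\nabla^2F|\le\delta$, then $\|\jb{p}[\varphi(h),F(x_j)]\|+\|[\nabla\varepsilon(p_j),F(x_j)]\|\le\mathrm C\delta$.
\item[(c)] $\|[V,\varphi(K)]u\|\le\mathrm C\|w^2u\|$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The commutators of $Q$ with up to four components of $x_{ij}$ are bounded. For the Fourier multipliers they are derivatives of the symbol. For functions of $h$, use the Helffer--Sj\"ostrand formula: the first commutator of $h$ is $h^{1/2}$-bounded, and the higher ones are bounded. This proves the claim for $s=\pm4$, and interpolation gives the rest.

(b) The Fourier representation of $\varepsilon$ bounds the commutators of $\varepsilon$ and $\nabla\varepsilon$ with $F$ by $\mathrm C\delta$. Thus $\|[h,F]\jb{p}^{-1}\|\le\mathrm C\delta$, and the Helffer--Sj\"ostrand formula applies again.

(c) For the pair $(i,j)$, regard $\varphi(K)$ as a function of $p_i-p_j$, with $p_i+p_j$, the other momenta and $H_f$ as parameters. It has uniformly bounded support and derivatives. Write it as a superposition of translations of $x_{ij}$ and use \eqref{eq:shiftV}.
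\end{proof}

\section{One electron coupled to massive photons}\label{app:massive}

Massive bosons can be slower than the electron, so an argument based on the difference of speeds is not available. The method of Section \ref{sec:dressing} does not depend on it. At weak coupling we obtain completeness above arbitrarily many boson thresholds, whereas \cite{DM} is restricted to energies below the second one.

\begin{theorem}
Let $N=1$ and $m_0>0$, and replace $H_f$ by $\d\Gamma(\omega)$, with $\omega(k)=(k^2+m_0^2)^{1/2}$. Then Theorem \ref{thm:AC} holds, with $\alpha_0$ depending also on $m_0$.
\end{theorem}

\begin{proof}
Sections \ref{sec:shell} and \ref{sec:dressing} apply with $\omega(k)$ as the photon energy, because $\omega$ is smooth, $\omega\ge|k|$, and $\omega\le\mathrm C$ for $|k|\le\Lambda$. For $N=1$ we have $w=0$ and $H_0=K$, and Proposition \ref{prop:dollard} is trivial. Only Lemma \ref{lm:few} needs a new proof, in the two cases that are used. Insert the cutoffs as before, fix the total momentum $P$, and write the resolvent as a time integral. Since $\jb{y}^{-2}\in\mathrm L^2(\R^3)$, it suffices to bound the kernel of the propagator in the two weighted position variables by $\mathrm C\jb{t}^{-3/2}$.

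With one photon, this kernel is an oscillatory integral with a smooth, compactly supported amplitude. Its phase is $t(E(P-k)+\omega(k))$ plus a linear function. The Hessian of $E(P-k)+\omega(k)$ is at least $1/2$, so stationary phase gives the bound.

With two photons, fix the outgoing position of photon $1$ and the incoming position of photon $2$. The kernel is then an operator from $\mathrm L^2(\d k_1)$ to $\mathrm L^2(\d k_2)$. Up to bounded multipliers on both sides, its integral kernel is $c_t(P-k_1-k_2)$, where $c_t=\chi_0(E)e^{-\i tE}$. Its norm is at most $\mathrm C\|\widehat{c_t}\|_\infty\le\mathrm C\jb{t}^{-3/2}$, again by stationary phase.
\end{proof}

\end{document}
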